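\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\wass}{\mathsf{W}_1}
\newcommand{\dd}{\,\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\tG}{\widetilde{G}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Second-Order Bias and Limit Laws for the Empirical\\ 1-Wasserstein Distance on the Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

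\begin{document}
\maketitle

\begin{abstract}
Inference with the 1-Wasserstein distance requires the law of $\wass(P_n,P)$, where $P_n$ is the empirical measure of a sample from $P$. Smoothed and sliced distances are often used because this law has not been available beyond the real line. We treat the unsmoothed distance for the uniform distribution on the $d$-dimensional torus. For every $d\ge3$ we prove that $\E\wass(P_n,P)=\beta_dn^{-1/d}+(\frac12a_d\kappa_d+o(1))n^{-1+1/d}$, where $\kappa_d$ is an explicit lattice constant and $a_d>0$ is the effective resistivity of a random network. This is the anomalous correction predicted by Caracciolo, Lucibello, Parisi and Sicuro, here for linear cost and one sample. We then find the limit law of $\wass(P_n,P)-\beta_dn^{-1/d}$ in dimensions three and four. It is a shifted weighted chi-square series at scale $n^{-2/3}$ when $d=3$, and Gaussian at scale $n^{-3/4}\sqrt{\log n}$ when $d=4$. The centering involves no unknown sequence of expectations. The main technical step is a stretched exponential tail bound for the lengths of transport rays, which compensates for the lack of strict convexity of the cost.
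\end{abstract}

\section{Introduction}

Goodness-of-fit tests and minimum distance estimators compare a model $P$ with the empirical measure $P_n:=n^{-1}\sum_{i=1}^n\delta_{X_i}$ of an i.i.d.\ sample. The 1-Wasserstein distance $\wass$ is a common choice, notably in generative modeling. To judge whether an observed distance is large, one needs its distribution when the model is correct.

Limit laws for $\wass(P_n,P)$ are known on the line \cite{dBGM} and on countable spaces \cite{TSM}. Goldfeld, Greenewald and Kato \cite{GGK} pointed out that no such law was known for general $P$ when $d>1$, and built a limit theory for a Gaussian-smoothed distance instead. Smoothing turns the Lipschitz class into a Donsker class. Without it, and for $d\ge3$, the distance has order $n^{-1/d}$ \cite{Dud} and is produced by the arrangement of neighboring sample points. Its fluctuations are polynomially smaller than its mean.

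\subsection{The Unsmoothed Distance and Contributions}

Let $P$ be uniform on $\R^d/\Z^d$. We determine the second term of $\E\wass(P_n,P)$ for all $d\ge3$, and the limit distribution for $d=3,4$. In dimension three the two results combine into
\[
n^{2/3}\big(\wass(P_n,P)-\beta_3n^{-1/3}\big)\stackrel{d}{\to}\frac{a_3}{2}\Big(\kappa_3+\sum_{k\in\Z^3\setminus\{0\}}\frac{Z_k^2-1}{4\pi^2|k|^2}\Big),
\]
where the $Z_k$ are independent standard Gaussians and $\kappa_3\approx-0.2258$. The same constant $a_3$ multiplies the bias and the fluctuation.

Both results come from a linear response theorem: far from a newly inserted sample point, the optimal dual potential changes by $-a_d$ times the Green function of the Laplacian. The linearized transport problem is an electrical network on the transport cells. For the Euclidean cost, long cells create very large conductances, which could in principle short-circuit the network. Most of the work consists in showing that long cells are rare.

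\subsection{Comparisons and Related Works}

Del Barrio and Loubes \cite{dBL} proved a central limit theorem for the quadratic cost whose limit degenerates when the two populations agree. Fluctuations of the quadratic cost on the torus were recently studied by Feng and Mordant \cite{FM} for $d=2,3,4$ and by Feng \cite{Feng} for $d\ge5$. These are the closest results to Theorem~\ref{thm:limit}. The linear cost has a degenerate Hessian, and even the positivity of $a_d$ requires proof.

The leading term of the mean has been studied extensively; see \cite{BB,GT,HW} for $d\ge3$ and \cite{AST,AGGT} for $d=2$. A constant-order correction for a planar quadratic problem is obtained in \cite{Xu}. For $d\ge3$, Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS} predicted a relative correction of order $n^{-(d-2)/d}$ to the bipartite matching cost. They computed its coefficient heuristically for the quadratic cost, through the Epstein zeta function, and conjectured the same exponent for other powers. Theorem~\ref{thm:mean} proves the one-sample, linear-cost form of this prediction. We know of no earlier proof of such an expansion for $d\ge3$.

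Several methods are borrowed. The effective energy is that of Dal Maso and Modica \cite{DM}. The passage from quantitative homogenization to large-scale Lipschitz bounds follows Armstrong and Smart \cite{AS}; see \cite{GHO} for large-scale regularity in quadratic transport. Our effective energy has no a priori upper bound on its Hessian, and we use the Ishii--Lions method \cite{IL} to do without one. The cells and their conductances are familiar from semi-discrete transport \cite{HS,KMT}. Local boundedness under moment conditions is in the spirit of \cite{ADS}, and deriving fluctuations from a homogenized linearization goes back to \cite{NS}. Our comparison of two tori resembles the interpolation method of \cite{GuT}.

\paragraph{Notation.} Throughout, $d\ge3$. The letters $C,c$ denote positive constants depending only on $d$, also when they appear as exponents. We use $|\cdot|$ for Euclidean norm, torus distance and volume. We write $Q_r:=[-r/2,r/2]^d$, $B(x,r)$ for a ball, and $tB$ for the concentric dilate of a ball $B$. The norm of $L^q(\PP)$ is $\|\cdot\|_q$. We fix a smooth even probability density $\rho$ supported in $B(0,1)$, and let $w^{(s)}:=w*(s^{-d}\rho(\cdot/s))$.

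\section{Background and preliminaries}

\textbf{Green function.} On a flat torus $\T$, let $\Gamma_\T$ be the mean-zero solution of $-\Delta\Gamma_\T=\delta_0-|\T|^{-1}$. Let $\Gamma_\infty$ be the decaying fundamental solution on $\R^d$, and set $\kappa(\T):=\lim_{x\to0}(\Gamma_\T(x)-\Gamma_\infty(x))$. For $\R^d/\Z^d$ we write $\Gamma$ and $\kappa_d$. The Fourier coefficients of $\Gamma$ are $\lambda_k:=(4\pi^2|k|^2)^{-1}$, $k\neq0$, and $\kappa_d$ is the zeta-regularized value of $\sum_k\lambda_k$.

\textbf{Microscopic units.} From now on $\T$ is a rectangular torus whose sides have length $L$ or $2L$, with $L$ large. For a finitely supported measure $\mu\neq0$ on $\T$, let $\bar\mu:=\mu(\T)/|\T|$. Kantorovich--Rubinstein duality gives
\begin{equation}\label{eq:dual}
F(\mu):=\wass(\mu,\bar\mu\dd x)=-\min\Big\{\int u\dd(\mu-\bar\mu\dd x):\ u\text{ is 1-Lipschitz}\Big\}.
\end{equation}
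If all sides equal $L=n^{1/d}$ and $\mu=\sum_{i\le n}\delta_{LX_i}$, then $F(\mu)=nL\,\wass(P_n,P)$.

\textbf{Potentials and rays.} Any one optimal plan determines a.e.\ the gradient of every minimizer in \eqref{eq:dual}. Hence there is exactly one minimizer $u_\mu$ with mean zero, and it depends continuously on $\mu$ in the uniform norm. It satisfies $u_\mu(y)=\min_X(u_\mu(X)+|y-X|)$, where $X$ ranges over the atoms. The functional $F$ is convex with derivative $-u_\mu$, so
\begin{equation}\label{eq:envelope}
F(\mu+\delta_x)-F(\mu)=-\int_0^1u_{\mu+m\delta_x}(x)\dd m .
\end{equation}
For $\mu=0$ we set $F=0$ and $u_\mu=0$. A \emph{ray} of $u_\mu$ is a segment along which $u_\mu$ increases at unit rate.

\textbf{Admissible processes.} A point process $\eta$ on $\T$ is \emph{admissible} if it is Poisson with unit intensity, or if
\begin{equation}\label{eq:paired}
\eta=\eta'+\eta''+(\eta''\text{ translated by }Le_j).
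\end{equation}
In \eqref{eq:paired} the $j$th side of $\T$ has length $2L$, and $\eta',\eta''$ are independent Poisson processes of intensities $1-t$ and $t/2$, for some $t\in[0,1]$. Every admissible process is stationary, and is unit Poisson on each cube of side $L/2$.

\textbf{Poisson calculus.} Write $D_xZ:=Z(\eta+\delta_x)-Z(\eta)$. For a unit Poisson process, the Poincar\'e inequality states that $\mathsf{Var}\,Z\le\int\E(D_xZ)^2\dd x$. If $Z$ grows at most linearly in the number of points, the derivative of $\E Z$ in a constant intensity is $\int\E D_xZ\dd x$ \cite[Chapters 18--19]{LP}. On a cube $Q$ of side at least one, if $|D_xZ|\le\Lambda$ always, then
\begin{equation}\label{eq:conc}
\PP(|Z-\E Z|\ge\Lambda t)\le Ce^{-ct^2/|Q|},\qquad 0\le t\le|Q|.
\end{equation}
This follows by conditioning on the number of points and applying the bounded differences inequality.

\section{Limit distribution theory for the 1-Wasserstein distance}\label{sec:main}

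In this section $P$ is uniform on $\R^d/\Z^d$, and $\wass$ is defined by the geodesic distance.

\begin{theorem}[Second-order bias]\label{thm:mean}
For every $d\ge3$ there are $\beta_d,a_d\in(0,\infty)$ such that
\[
\E\wass(P_n,P)=\beta_dn^{-1/d}+\tfrac12a_d\kappa_d\,n^{-1+1/d}+o(n^{-1+1/d}).
\]
\end{theorem}

The proof is in Appendix~\ref{app:mean}. It compares a torus with its double cover by gradually making the sample on the cover periodic. The same two constants appear in the limit laws.

\begin{theorem}[Limit distributions]\label{thm:limit}
(i) If $d=3$, then
\[
n^{2/3}\big(\wass(P_n,P)-\beta_3n^{-1/3}\big)=\frac{a_3}2\Big(\kappa_3+\frac1n\sum_{i\ne j}\Gamma(X_i-X_j)\Big)+r_n,\qquad\E|r_n|\to0 .
\]
The left side converges in distribution to $\frac{a_3}2\big(\kappa_3+\sum_{k\ne0}\lambda_k(Z_k^2-1)\big)$.

(ii) If $d=4$, then
\[
\frac{n^{3/4}}{\sqrt{\log n}}\big(\wass(P_n,P)-\beta_4n^{-1/4}\big)\stackrel d\to\cN\Big(0,\frac{a_4^2}{64\pi^2}\Big).
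\]
\end{theorem}

The proof is in Appendix~\ref{app:limit}.

\begin{remark}[Centering]
As stressed in \cite{GGK}, a limit theorem centered at the expected empirical cost leaves an unknown sequence in every critical value. Here the centering and the limit depend only on two numbers, $\beta_d$ and $a_d$. We have no closed form for them. Appendix~\ref{app:rays} identifies $\beta_d$ through a cell problem, and Appendix~\ref{app:response} identifies $1/a_d$ as an effective conductivity.
\end{remark}

\begin{corollary}[Local alternatives]\label{cor:power}
Let $d=3$, and draw the sample from the density $1+n^{-1/2}\phi$, where $\phi$ is bounded with mean zero. Let $\phi_k$ be the coefficients of $\phi$ in the real orthonormal trigonometric basis. Then the statistic in Theorem~\ref{thm:limit}(i) converges in distribution to $\frac{a_3}2\big(\kappa_3+\sum_{k\neq0}\lambda_k((Z_k+\phi_k)^2-1)\big)$.
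\end{corollary}

Thus the $\wass$ test of uniformity has nontrivial power against perturbations of size $n^{-1/2}$, although the statistic itself has size $n^{-1/3}$.

\section{Structure of the Optimal Potential}\label{sec:structure}

\subsection{Lengths of Transport Rays}

Fix $\eps_0:=10^{-6}/d$.

\begin{theorem}[Short rays]\label{thm:rays}
There are $\beta_d,\alpha>0$ with the following property. For all large $L$ and every admissible $\eta$, there are an event $\cA$ and an $\eps_0$-Lipschitz function $R:\T\to[1,\infty)$, both determined by $\eta$, such that
\[
\PP(\cA^c)\le Ce^{-L^c},\qquad \sup_x\PP(R(x)>t)\le Ce^{-c\sqrt t}.
\]
On $\cA$ we have $R\le L^{1/(2d)}$, $|\bar\eta-1|\le L^{-5/4}$, and $\eta(B(x,t))\le Ct^d$ for $t\ge R(x)$. Moreover, on $\cA$, every $\mu$ obtained from $\eta$ by adding at most two atoms of mass at most one satisfies:

(i) $\big|F(\mu)/|\T|-\beta_d\big|\le L^{-\alpha}$ and $\sup|u_\mu|\le L^{1-\alpha}$;

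(ii) for every $x$, each ray of $u_\mu$ containing $x$ has length less than $R(x)$.
\end{theorem}

The proof is in Appendix~\ref{app:rays}. Although $|\nabla u_\mu|=1$ a.e., we show that the slope of $u_\mu$ is bounded away from one on scales above $R$.

\subsection{Linear Response}

\begin{theorem}[Linear response]\label{thm:response}
There are $a_d\in(0,\infty)$ and a bounded function $\epsilon(r)$, decreasing to $0$ as $r\to\infty$, such that for all large $L$ and every admissible $\eta$, with $u=u_\eta$:

(i) $\|D_0F+u(0)\|_2\le C$, and $\|D_0u(y)\|_2\le C(1+|y|)^{2-d}$ for all $y$;

(ii) $\|D_0u(y)+a_d\Gamma_\T(y)\|_2\le\epsilon(|y|)\,|y|^{2-d}$ for $y\neq0$;

(iii) $\|D_0D_zF-a_d\Gamma_\T(z)\|_2\le\epsilon(|z|)\,|z|^{2-d}$ for $|z|\ge L^{1/d}$.
\end{theorem}

The proof is in Appendix~\ref{app:response}. Part (iii) gives the bias, while (i) and (ii) give the fluctuations.

\section{Summary and concluding remarks}

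For the uniform law on the torus, we obtained the second-order bias of the empirical 1-Wasserstein distance for all $d\ge3$, and its limit law for $d=3,4$. All of these are governed by one response coefficient.

The results do not cover nonuniform densities or domains with boundary. Stationarity is used, in particular, to conclude that $\E u_\eta=0$. Without it, the mean potential contributes a linear statistic whose size we have not determined. The two-sample distance also needs a different argument, since its cost is piecewise linear in the masses. Rates of convergence and numerical values of $a_d$ remain to be found.

\appendix
\section*{Appendices}

We abbreviate $a=a_d$ and $\beta=\beta_d$. Appendix~\ref{app:main} assumes Theorems~\ref{thm:rays} and \ref{thm:response}, which are proved afterwards. Since $|u_\mu|\le CL$ and $|D_xF|\le CL$ always, the event $\cA^c$ contributes negligibly to every expectation below.

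\section{Proofs for Section~\ref{sec:main}}\label{app:main}

\subsection{Proof of Theorem~\ref{thm:mean}}\label{app:mean}

Let $e(\T):=\E F(\eta)/|\T|$ for a unit Poisson process $\eta$. By Theorem~\ref{thm:rays}(i), $e(\T)\to\beta$ as $L\to\infty$.

Let $\T'$ be obtained by doubling a side of $\T$ of length $L$, and let $z=Le_j$ be the corresponding translation. Denote the process \eqref{eq:paired} on $\T'$ by $\eta_t$. Then $\eta_0$ is Poisson on $\T'$, and $\eta_1$ is the lift of a unit Poisson process on $\T$. Lifting doubles $F$, because a potential on $\T'$ can be averaged with its translate. Differentiating in the intensities and using stationarity,
\[
\frac1{|\T'|}\frac{\mathsf d}{\mathsf dt}\E F(\eta_t)=\tfrac12\E\big[F(\eta_t+\delta_0+\delta_z)-F(\eta_t)\big]-\E D_0F(\eta_t)=\tfrac12\E D_0D_zF(\eta_t).
\]
Theorem~\ref{thm:response}(iii) therefore gives $e(\T)-e(\T')=\frac a2\Gamma_{\T'}(z)+o(L^{2-d})$. On the other hand, $\Gamma_\T(x)=\Gamma_{\T'}(x)+\Gamma_{\T'}(x+z)$, so $\Gamma_{\T'}(z)=\kappa(\T)-\kappa(\T')$. Start from the cubic torus of side $L$, double the sides one at a time, and continue indefinitely. Summing the resulting identities yields
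\begin{equation}\label{eq:poissonmean}
\E F(\eta)=\beta L^d+\tfrac a2\kappa_dL^2+o(L^2).
\end{equation}

To fix the sample size, take $L=n^{1/d}$. Let $F_k$ be the value of $F$ at the first $k$ points of an i.i.d.\ uniform sequence on this torus, and let $N$ be an independent Poisson variable with mean $n$. Put $f(k):=\E F_k$ and $f''(k):=f(k+2)-2f(k+1)+f(k)$. Discrete Taylor expansion around $n$ gives
\[
\E f(N)-f(n)=\sum_{k\ge n}f''(k)\,\E(N-k-1)_++\sum_{k<n}f''(k)\,\E(k+1-N)_+ .
\]
Each weight is at most $\E[(N-n)1_{N>k}]=\E[(n-N)1_{N\le k}]=n\PP(N=k)$. Also, $f''(N)$ is the conditional expectation, given $N$, of the average of $D_0D_zF$ over $z$. As $\Gamma_\T$ has mean zero,
\[
|\E f(N)-f(n)|\le n\E|f''(N)|\le\int_\T\E|D_0D_zF-a\Gamma_\T(z)|\dd z=o(L^2).
\]
Here Theorem~\ref{thm:response}(iii) handles $|z|\ge L^{1/d}$. The remaining region has volume $O(L)$, and there $\E|D_0D_zF|\le CL^{1-\alpha}$ by \eqref{eq:envelope} and Theorem~\ref{thm:rays}(i). Hence \eqref{eq:poissonmean} holds for $f(n)$. Divide by $nL$. \qed

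\subsection{Proof of Theorem~\ref{thm:limit} and Corollary~\ref{cor:power}}\label{app:limit}

Keep the notation above. Let $\Gamma^*:=\Gamma_\T$ if $d=3$ and $\Gamma^*:=\Gamma_\T*\rho$ if $d=4$, and set $s^2:=\int_\T(\Gamma^*)^2$. For $d=3$ we have $s^2\asymp L$. For $d=4$ we have $s^2\sim(8\pi^2)^{-1}\log L$, since $\Gamma_\T(y)=(4\pi^2|y|^2)^{-1}+O(L^{-2})$.

Let $T$ be the sum of $\Gamma^*(X-X')$ over unordered pairs of distinct points of the Poisson process $\eta$. Then $\E T=0$ and $D_xT=\Gamma^**\eta(x)$. By stationarity, $Y:=u_\eta(0)+a\Gamma^**\eta(0)$ has mean zero. The Poincar\'e inequality, stationarity and Theorem~\ref{thm:response}(i),(ii) give
\[
\E Y^2\le\int_\T\E\big(D_0u(y)+a\Gamma^*(y)\big)^2\dd y=o(s^2).
\]
A second application gives
\[
\mathsf{Var}(F-aT)\le n\,\E\big(D_0F+u(0)-Y\big)^2=o(ns^2).
\]

We next pass to $n$ points. By convexity, $F_{j+k}-F_j$ is the sum of a nonnegative variable and the values of minus the $j$-point potential at the $k$ new points. Those values have a centered sum with $L^2$ norm at most $CL\sqrt k$. Convexity also shows that $f(j)/j$ is nonincreasing. It is bounded for $j\ge n/2$, so
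\[
\E|F_{j+k}-F_j|\le f(j+k)-f(j)+CL\sqrt k\le C(k+L\sqrt k),\qquad j\ge n/2 .
\]
Thus $\E|F_N-F_n|\le C(\sqrt n+Ln^{1/4})$, which is $o(\sqrt n\,s)$ in both dimensions. Let $T_k$ be the pair sum for the first $k$ points. Its terms are orthogonal, so $\E(T_N-T_n)^2\le C\sqrt n\,s^2$. We conclude that
\begin{equation}\label{eq:reduction}
\E|F_n-\E F_n-aT_n|=o(\sqrt n\,s).
\end{equation}

If $d=3$, then $\sqrt n\,s\asymp L^2$, $L^{-2}F_n=n^{2/3}\wass(P_n,P)$, and $L^{-2}T_n=\frac1{2n}\sum_{i\neq j}\Gamma(X_i-X_j)$. The expansion follows from \eqref{eq:reduction} and Theorem~\ref{thm:mean}. Since $\sum_k\lambda_k^2<\infty$, truncating the Fourier series and applying the multivariate central limit theorem gives the limit law. The same argument gives joint convergence with the log-likelihood ratio in Corollary~\ref{cor:power}, which then follows from Le Cam's third lemma.

If $d=4$, we use Hall's theorem \cite[Theorem 1]{Hall}. It states that a degenerate $U$-statistic with symmetric kernel $K_n$ and kernel eigenvalues $\nu_k$ is asymptotically normal after standardization if
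\[
\Big(\sum_k\nu_k^4+n^{-1}\E K_n^4\Big)\Big/(\E K_n^2)^2\to0 .
\]
Here $|\nu_k|\le CL^{-2}|k|^{-2}$, $\E K_n^4\le C/n$ and $\E K_n^2=s^2/n$, so the ratio is $O((\log n)^{-2})$. Moreover, $\mathsf{Var}\,T_n\sim ns^2/2\sim n\log n/(64\pi^2)$. Finally, $\E F_n=\beta n+O(\sqrt n)$ by Theorem~\ref{thm:mean}, and $F_n=n^{5/4}\wass(P_n,P)$. \qed

\section{Proof of Theorem~\ref{thm:rays}}\label{app:rays}

\subsection{The effective energy}

Let $\eta$ be unit Poisson and write $I_U(w):=\int_Uw\dd(\eta-\mathsf dx)$. If the Borel set $U$ lies in a cube of side $b\ge1$, then
\begin{equation}\label{eq:dudley}
\E\sup\{|I_U(w)|:\ w\text{ is 1-Lipschitz},\ |w|\le9db\}\le Cb^d .
\end{equation}
Indeed, expand $w$ on dyadic subcubes down to unit scale. Cubes of side $t$ contribute at most $Ct(b/t)^dt^{d/2}$, and these terms sum to $O(b^d)$ because $d\ge3$.

For $|p|\le1$ define
\[
H_\ell(p):=\ell^{-d}\,\E\min\{I_{Q_\ell}(\phi):\ \phi|_{\partial Q_\ell}=0,\ |p+\nabla\phi|\le1\}.
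\]
This function is convex with values in $[-C,0]$, and hence is $C/t$-Lipschitz on $\{|p|\le1-t\}$. Packing a large cube with rotated copies of $Q_\ell$ shows that $\limsup_rH_r(p)\le H_\ell(Op)$ for every orthogonal $O$. Therefore $H_\ell$ converges to $H:=\inf_\ell H_\ell$, and $H(p)=h(|p|)$ with $h$ convex and nondecreasing. We redefine $h(1):=h(1-)$, which preserves $H\le H_\ell$.

Put $\gamma:=1/60$. Call a cube $Q$ of side $r$ \emph{good} if the following hold, where the given functions in (a) and (b) are bounded by $9dr$.
\begin{itemize}
\item[(a)] Each 1-Lipschitz $w$ is uniformly within $r^{1-\gamma}$ of a 1-Lipschitz $v$ with $\int_QH(\nabla v)\le I_Q(w)+r^{d-\gamma}$.
\item[(b)] Each 1-Lipschitz $v$ is uniformly within $r^{1-\gamma}$ of a 1-Lipschitz $w$ with $I_Q(w)\le\int_QH(\nabla v)+r^{d-\gamma}$.
\item[(c)] $\eta(Q)\le2r^d$, and some 1-Lipschitz $\phi$ vanishing on $\partial Q$ has $I_Q(\phi)\le H(0)r^d+r^{d-\gamma}$.
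\end{itemize}

\begin{lemma}[Most cubes are good]\label{lem:good}
A cube of side $r\ge1$ is good with probability at least $1-Ce^{-\sqrt r}$.
\end{lemma}

\begin{proof}
Take $Q=Q_r$ with $r$ large, and set
\[
\eps=r^{-1/20},\quad s=\eps r,\quad\ell=\eps^2r,\quad b=\eps^3r,\quad\delta=\eps^4r,\quad\tau=r^{-1/50}.
\]
Extend functions from $Q$ to $\R^d$ by composing with the nearest-point projection. For a cube $U$ and a 1-Lipschitz $w$, let
\[
V_U(w):=\min\{I_U(\phi):\ |\phi|\le\delta,\ |\nabla(w+\phi)|\le1\text{ on }U\}.
\]
The 1-Lipschitz functions on $Q$ bounded by $9dr$ have a uniform $\delta$-net $\cN$ with $\log\#\cN\le C(r/\delta)^d=Cr^{d/5}$ \cite[Theorem 2.7.1]{VW}. Apply \eqref{eq:conc} with $\Lambda=Cr$. Since $\eps^2r^{d-2}\gg r^{d/5}$, with probability at least $1-Ce^{-\sqrt r}$ we have
\begin{equation}\label{eq:net}
|I_Q(g)+V_Q(g)-\E V_Q(g)|\le\eps r^d\quad\text{for all }g\in\cN\cup\{(1-\tau)f^{(s)}:f\in\cN\}.
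\end{equation}

\emph{Lower bound.} The functional $\cV:=\ell^{-d}\E V_{Q_\ell}$ is convex, with values in $[-C,0]$. Restrict the optimizer of $V_Q(g)$ to translates of $Q_\ell$ and average, using \eqref{eq:dudley} for those that meet $\partial Q$. Then apply Jensen's inequality to the mollification. This gives
\[
\E V_Q(g)\ge\int_Q\cV(g(x+\cdot))\dd x-C\eps r^d\ge\int_Q\cV(g^{(s)}(x+\cdot))\dd x-C'\eps r^d .
\]
Let $w$ be 1-Lipschitz and within $\delta$ of $g$, and let $p=\nabla w^{(s)}(x)$. Then $|\nabla g^{(s)}-p|\le C\eps$ on $x+Q_\ell$. Let $\phi$ be optimal for $V_{Q_\ell}(g^{(s)}(x+\cdot))$, and set $\zeta=\min(1,\dist(\cdot,\partial Q_\ell)/b)$. We have $|p+\nabla(\zeta\phi)|\le1+C\eps$. So, for a suitable $\lambda=1-C\eps$, the function $\lambda\zeta\phi$ competes in the definition of $H_\ell(\lambda p)$. Applying \eqref{eq:dudley} on $Q_\ell$, and on cubes of side $b$ covering the boundary layer, gives $\E|I_{Q_\ell}(\phi-\lambda\zeta\phi)|\le C\eps\ell^d$. Thus $\cV(g^{(s)}(x+\cdot))\ge H_\ell(\lambda p)-C\eps$.

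Since $I_Q(w)\ge I_Q(g)+V_Q(g)$, on the event \eqref{eq:net} every $w$ in (a) satisfies
\begin{equation}\label{eq:lower}
I_Q(w)\ge\int_QH_\ell(\lambda\nabla w^{(s)})-C\eps r^d .
\end{equation}
This proves (a), with $v=\lambda w^{(s)}$.

\emph{A rate for $H_\ell$.} Apply \eqref{eq:lower} to $w=p\cdot x+\phi$, with $\phi$ optimal for $H_r(p)$. The average of $\lambda\nabla w^{(s)}$ over $Q$ is $p+O(\eps)$. Using Jensen's inequality and taking expectations, we get $H_r(p)\ge H_\ell(p)-C\eps/t$ for $|p|\le1-t$. This is trivially true when $t\le C\eps$. Here $r=\ell^{10/9}$ and $\eps=\ell^{-1/18}$, so iteration gives
\begin{equation}\label{eq:rate}
0\le H_\ell(p)-H(p)\le C\ell^{-1/18}/t,\qquad|p|\le1-t,
\end{equation}
for every $\ell\ge1$. Together with \eqref{eq:conc}, this proves (c) with the required probability.

\emph{Upper bound.} Given $v$, choose $f\in\cN$ within $\delta$ of it, and put $g=(1-\tau)f^{(s)}$. Pack $Q$ with cubes $U$ of side $\delta$. Let $p_U$ be the value of $\nabla g$ at the center of $U$, and let $\phi_U$ be the optimizer on $U$ in the definition of $H_\delta(p_U)$. On $U$ we have $|\phi_U|\le\delta$ and
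\[
|\nabla g+(1-\eps)\nabla\phi_U|\le(1-\eps)+\eps(1-\tau)+C\eps^3\le1 .
\]
Hence $(1-\eps)\sum_U\phi_U$ competes for $V_Q(g)$. By \eqref{eq:rate}, the inequality $\delta^{-1/18}\le\tau^2$, and Jensen's inequality,
\[
\E V_Q(g)\le\int_QH((1-\tau)\nabla v^{(s)})+C\tau r^d\le\int_QH(\nabla v)+C'\tau r^d .
\]
Let $w$ be the sum of $g$ and the optimizer of $V_Q(g)$. Then $|w-v|\le C\tau r$, and \eqref{eq:net} gives (b).
\end{proof}

\subsection{Uniform convexity}

\begin{lemma}[Gain from interpolation]\label{lem:gain}
Let $\Omega$ be a cube of side at least one, or the torus $\T$. Let $S\subset\Omega$ be finite and nonempty, and let $w_0,w_1$ be 1-Lipschitz. Set $w_t=(1-t)w_0+tw_1$ and $U_t(y)=\min_{X\in S}(w_t(X)+|y-X|)$. Then $w_t\le U_t\le w_t+2\dist(\cdot,S)$, and
\[
\Big(\int_\Omega|\nabla(U_{2/3}-U_{1/3})|\Big)^2\le C(|\Omega|+\#S)\int_\Omega(U_{1/2}-w_{1/2}).
\]
\end{lemma}

\begin{proof}
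The first assertion is immediate. Let $\vartheta=1/\dist(\cdot,S)$, so that $\int_\Omega\vartheta\le|\Omega|+C\#S$. Each function in the minimum has Hessian in $(y,t)$ at most $\mathrm{diag}(\vartheta\,\mathrm I_d,0)$. Restricting to lines shows that this property passes to the minimum; on the torus we minimize over periodic lifts. Hence $M:=\mathrm{diag}(\vartheta\,\mathrm I_d,0)-\nabla^2_{y,t}U$ is a positive semidefinite matrix of measures.

Let $A=\mathrm{int}\,\Omega\times(\frac14,\frac34)$ and let $e$ be a coordinate direction. Since $|\nabla_yU|\le1$, we have $M_{ee}(A)\le C(|\Omega|+\#S)$. Concavity in $t$ gives
\[
M_{tt}(A)\le8\int_\Omega\big(U_{1/2}-\tfrac12(U_0+U_1)\big)\le8\int_\Omega(U_{1/2}-w_{1/2}).
\]
Finally, $\int_\Omega|\partial_e(U_{2/3}-U_{1/3})|\le|M_{et}|(A)\le(M_{ee}(A)M_{tt}(A))^{1/2}$.
\end{proof}

\begin{lemma}[Uniform convexity]\label{lem:convex}
For some $c_*>0$, the function $H(p)-c_*|p|^2$ is convex on the closed unit ball.
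\end{lemma}

\begin{proof}
Fix $|p_0|,|p_1|<1$. On $Q=Q_r$ let $w_j=p_j\cdot x+\phi_j$, with $\phi_j$ optimal for $H_r(p_j)$. With probability tending to one as $r\to\infty$, the cube is good, $I_Q(w_j)=(H(p_j)+o(1))r^d$, and every point of $Q$ is within $\sqrt r$ of $S:=\eta\cap Q$. Apply Lemma~\ref{lem:gain}.

By its boundary values, $U_t$ has average gradient $(1-t)p_0+tp_1+o(1)$. Since $U_{1/2}=w_{1/2}$ on $S$, the lemma gives
\[
I_Q(w_{1/2})-I_Q(U_{1/2})=\int_Q(U_{1/2}-w_{1/2})\ge(c|p_1-p_0|^2-o(1))r^d .
\]
By (a) and Jensen's inequality, $I_Q(U_{1/2})\ge(H(\frac{p_0+p_1}2)-o(1))r^d$. Therefore $\frac12(H(p_0)+H(p_1))-H(\frac{p_0+p_1}2)\ge c|p_1-p_0|^2$. Continuity of $H$ finishes the proof.
\end{proof}

In particular, $\beta:=-H(0)>0$. An \emph{$H$-minimizer} on $Q$ is a 1-Lipschitz function that minimizes $\int_QH(\nabla v)$ among 1-Lipschitz functions with the same boundary values. Set $\alpha:=\gamma/(4d+8)$.

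\begin{lemma}[Approximation]\label{lem:approx}
Let $Q$ be a good cube of side $r\ge1$. Let $u$ be 1-Lipschitz, and suppose that $I_Q(u)\le I_Q(w)+r^{d-\gamma}$ for every 1-Lipschitz $w$ equal to $u$ on $\partial Q$. Then some $H$-minimizer $v$ satisfies $\sup_Q|u-v|\le Cr^{1-2\alpha}$.
\end{lemma}

\begin{proof}
Assume that $u$ vanishes at the center, and put $\eps=r^{-\gamma}$. Let $m(t)$ be the minimum of $\int_QH(\nabla v)$ over 1-Lipschitz $v$ with $|v-u|\le tr$ on $\partial Q$. This function of $t$ is convex and nonincreasing, with values in $[-Cr^d,0]$. So for $t=\sqrt\eps$ we have $m(t)-m(t+2\eps)\le C\sqrt\eps\,r^d$. Let $v$ attain $m(t)$. It is an $H$-minimizer. Let $w$ be the function that (b) associates with $v$.

Set $u'=u-2tr$. On $\partial Q$ we have $u'\le w$, so $I_Q(u'\wedge w)\ge I_Q(u')-\eps r^d$. Linearity gives
\[
I_Q(u'\vee w)=I_Q(u')+I_Q(w)-I_Q(u'\wedge w)\le m(t)+2\eps r^d .
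\]
By (a), some $v'$ within $\eps r$ of $u'\vee w$ has $\int_QH(\nabla v')\le m(t)+3\eps r^d$. On $\partial Q$ we have $|v'-v|\le2\eps r$, so $(v+v')/2$ competes for $m(t+2\eps)$. Lemma~\ref{lem:convex} yields $\int_Q|\nabla(v-v')|^2\le C\sqrt\eps\,r^d$.

The function $f=(|v-v'|-2\eps r)_+$ is 2-Lipschitz and vanishes on $\partial Q$. Hence $(\max f)^{d+2}\le C\int f^2\le C\sqrt\eps\,r^{d+2}$. It follows that $u\le v+Cr^{1-2\alpha}$. For the opposite bound use $u+2tr$ and exchange maxima with minima.
\end{proof}

\subsection{A gradient estimate}

We do not know that $h''$ is bounded above. The following estimate does not need this.

\begin{lemma}[Propagation of a slope bound]\label{lem:IL}
There are $K,\delta_0>0$ with the following property. Let $\theta\in[\frac14,\frac12]$ and $0<\delta\le\delta_0$. Suppose that an $H$-minimizer $v$ on $Q_1$ satisfies $v(x)-v(y)\le\theta|x-y|+\delta$ for all $x,y\in Q_1$. Then $v$ is $(\theta+K\delta)$-Lipschitz on $Q_{1/2}$.
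\end{lemma}

\begin{proof}
Choose $\Lambda$ so that $h'(s)/s\le2c_*\Lambda$ on $[\frac1{10},\frac45]$. We claim that if $\phi$ is $C^2$ and $v-\phi$ has an interior local maximum at $x$, with $p=\nabla\phi(x)$ and $\frac18<|p|<\frac34$, then
\begin{equation}\label{eq:visc}
X\nu\cdot\nu+\Lambda(\tr_{\nu^\perp}X)_+\ge0,\qquad X=\nabla^2\phi(x),\quad\nu=p/|p| .
\end{equation}
Otherwise the expression is negative near $x$, and we may assume that the maximum is strict. Let $h_k$ be smooth mollifications of $h$, so that $h_k''\ge2c_*$. Near $x$, with $\nu=\nabla\phi/|\nabla\phi|$,
\[
\mathrm{div}\big(h_k'(|\nabla\phi|)\nu\big)=h_k''\,\nabla^2\phi\,\nu\cdot\nu+\frac{h_k'}{|\nabla\phi|}\tr_{\nu^\perp}\nabla^2\phi\le0 .
\]
In the limit we obtain a bounded field $\xi\in\partial H(\nabla\phi)$ with $\mathrm{div}\,\xi\le0$. Near $x$ let $f=(v-\phi-t)_+$, with $t$ slightly below the maximum, and extend $f$ by zero. Then $v-f$ is 1-Lipschitz and
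\[
\int H(\nabla v)-\int H(\nabla(v-f))\ge\int\big(\xi\cdot\nabla f+c_*|\nabla f|^2\big)>0 .
\]
This contradicts minimality and proves the claim. By continuity, \eqref{eq:visc} holds on the closed second-order superjets of $v$ with $\frac18<|p|<\frac34$. It also holds for $-v$, since $H$ is even.

Fix $x_0\in Q_{1/2}$, and assume that $K\delta\le\frac18$ and $\delta$ is small. Put
\[
\omega(t)=\theta t+K\delta\big(t-t^2/(4\sqrt d)\big),\qquad\chi(x)=16\delta|x-x_0|^2 .
\]
Suppose that $v(x)-v(y)-\omega(|x-y|)-\chi(x)-\chi(y)$ has a positive maximum on $Q_1\times Q_1$, attained at $(x,y)$. Then $x\ne y$, and both points are interior because $\chi\ge\delta$ on $\partial Q_1$. Let $t=|x-y|$ and $e=(x-y)/t$. As $v$ is 1-Lipschitz, $\chi(x)+\chi(y)\le t$. Thus $|\nabla\chi|^2\le64\delta t$ at both points.

By the theorem on sums \cite[Theorem 3.2]{CIL}, there are matrices $X,Y$ such that $(\omega'e+\nabla\chi(x),X)$ and $(-\omega'e+\nabla\chi(y),Y)$ belong to the closed superjets of $v$ at $x$ and of $-v$ at $y$, and
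\[
X\xi\cdot\xi+Y\xi'\cdot\xi'\le\omega''\,((\xi-\xi')\cdot e)^2+\frac{\omega'}t|(\xi-\xi')^\perp|^2+33\delta(|\xi|^2+|\xi'|^2)
\]
for all $\xi,\xi'$. Here $\perp$ denotes projection onto $e^\perp$. The directions $\nu$ of $\omega'e+\nabla\chi(x)$ and $\nu'$ of $\omega'e-\nabla\chi(y)$ are within $C\sqrt{\delta t}$ of $e$. Testing with $(\nu,0)$ and $(0,\nu')$ shows that both $X\nu\cdot\nu$ and $Y\nu'\cdot\nu'$ are at most $(C-cK)\delta$. Testing with orthonormal bases of $\nu^\perp$ and $\nu'^\perp$ that differ by $O(\sqrt{\delta t})$ gives $\tr_{\nu^\perp}X+\tr_{\nu'^\perp}Y\le C\delta$.

One of these two traces is thus at most $C\delta$. The constants do not depend on $K$, so for large $K$ we contradict \eqref{eq:visc} at $x$ or at $y$. The maximum is therefore nonpositive. Setting one variable equal to $x_0$ bounds the local slope of $v$ at $x_0$ by $\theta+K\delta$.
\end{proof}

\subsection{Conclusion of the proof}

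Let $\mathcal Z$ be a maximal 1-separated subset of $\T$. Consider the cubes $z+Q_{r_k}$ with $z\in\mathcal Z$ and $r_k=2^{-k}L\in[1,L/2]$. For a large constant $r_*$, define
\[
R(x):=r_*\vee\max\{100r_k-\eps_0|x-z|:\ z+Q_{r_k}\text{ is not good}\}.
\]
Let $\cA$ be the event that $R\le L^{1/(2d)}$ everywhere, $|\bar\eta-1|\le L^{-5/4}$, and all cubes in a fixed tiling of $\T$ by cubes of side $L/2$ are good. Lemma~\ref{lem:good}, union bounds and Poisson tail bounds give the stated probabilities. If $|x-z|\le1$, every cube $z+Q_{r_k}$ with $r_k\ge R(x)/50$ is good. By (c), this gives the counting bound.

Work on $\cA$ and let $u=u_\mu$. On a cube of side $r\le L/2$, replacing $\mu-\bar\mu\dd x$ by $\eta-\mathsf dx$ changes the integral of a function of size $O(r)$ by $O(r^{d-1/4})$. So $u$ satisfies the minimality hypothesis of Lemma~\ref{lem:approx} whenever $r$ is large.

Apply (a) to $u$ on each cube $Q$ of the tiling, obtaining functions $v_Q$. Compare $u$ in \eqref{eq:dual} with the sum of the functions from (c). Since $H(p)\ge H(0)+c_*|p|^2$,
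\[
H(0)|\T|+c_*\sum_Q\int_Q|\nabla v_Q|^2-CL^{d-\gamma}\le-F(\mu)\le H(0)|\T|+CL^{d-\gamma}.
\]
As in Lemma~\ref{lem:approx}, the resulting gradient bound implies $\osc_\T u\le CL^{1-2\alpha}$. This proves (i).

Fix $x$, and $z\in\mathcal Z$ with $|x-z|\le1$. We claim that, as long as $r_k\ge R(x)/50$,
\begin{equation}\label{eq:slope}
u(y)-u(y')\le\theta_k|y-y'|+r_k^{1-\alpha}\qquad(y,y'\in z+Q_{r_k}),
\end{equation}
where $\theta_1=\frac14$ and $\theta_{k+1}=\theta_k+2Kr_k^{-\alpha}$. All these $\theta_k$ are at most $\frac12$ if $r_*$ is large. The case $k=1$ follows from the oscillation bound. Given \eqref{eq:slope}, the function $v$ of Lemma~\ref{lem:approx} satisfies the hypothesis of Lemma~\ref{lem:IL} after rescaling, with $\delta=2r_k^{-\alpha}$. So $v$ is $\theta_{k+1}$-Lipschitz on $z+Q_{r_{k+1}}$. Since $2Cr_k^{1-2\alpha}\le r_{k+1}^{1-\alpha}$, the claim follows.

At the last such scale, $r=r_k<R(x)/25$. A ray of length $R(x)$ containing $x$ would contain a segment of length $r/4$ inside $z+Q_r$. Then \eqref{eq:slope} would give $r/4\le r/8+r^{1-\alpha}$, which is false for large $r_*$. This proves (ii). \qed

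\section{Proof of Theorem~\ref{thm:response}}\label{app:response}

We work on $\cA$, and set quantities that are defined only there to zero elsewhere. Let
\[
\mu=\eta+m_0\delta_0+m_1\delta_z,\qquad m_0\in(0,1],\quad m_1\in[0,1],\quad|z|\ge L^{1/d}.
\]
All estimates are uniform in these parameters.

\subsection{The network of cells}

Call the atoms $X_i$ of $\mu$ \emph{sites}. Put $\psi_i=u_\mu(X_i)$, $R_i=R(X_i)$ and
\[
C_i:=\{y:\ u_\mu(y)=\psi_i+|y-X_i|\}.
\]
Distinct cells overlap in null sets, so $|C_i|=\mu(\{X_i\})/\bar\mu$. By Theorem~\ref{thm:rays}, $C_i\subset B(X_i,R_i)$, and we may compute in Euclidean coordinates. Let $\Sigma_{ij}=C_i\cap C_j$, let $|\Sigma_{ij}|$ be its area, and define
\[
c_{ij}:=\int_{\Sigma_{ij}}\frac{\mathsf d\mathcal H^{d-1}(y)}{|\mathbf n_i(y)-\mathbf n_j(y)|},\qquad\mathbf n_i(y):=\frac{y-X_i}{|y-X_i|},\qquad(\cL v)_i:=\sum_{j\neq i}c_{ij}(v_i-v_j).
\]
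Two sites are neighbors if $c_{ij}>0$. We identify a function on the sites with the function on $\T$ that is constant on each cell.

\begin{lemma}[Conductances]\label{lem:cond}
Near a configuration whose cells are bounded and have positive volume, the volumes are $C^1$ functions of the positions and of $\psi$. Their differential in $\psi$ is $-\cL$. In addition,
\[
c_{ij}|X_i-X_j|\le CR_i^d,\qquad|\Sigma_{ij}|\le\min(2c_{ij},CR_i^{d-1}).
\]
\end{lemma}

\begin{proof}
Let $\ell=|X_j-X_i|$ and $b=\psi_i-\psi_j$. Positivity of the volumes forces $|b|<\ell$. A point $X_i+r\omega$, with $|\omega|=1$, lies in $C_i$ exactly when $rA_j(\omega)\le1$ for all $j\neq i$, where
\[
A_j(\omega)=2\big(b+\omega\cdot(X_j-X_i)\big)/(\ell^2-b^2).
\]
The affine functions $A_j$ are distinct, so ties occur on a null set of directions. Thus $|C_i|=d^{-1}\int(\max_jA_j)^{-d}\dd\omega$ is $C^1$. Raising $\psi_j$ moves $\Sigma_{ij}$ with normal speed $1/|\mathbf n_i-\mathbf n_j|$, which gives the differential.

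For $y\in\Sigma_{ij}$, let $r_i,r_j\le2R_i$ be its distances to the two sites, and let $\tau^2=1-b^2/\ell^2$. The identity $\ell^2=(r_i-r_j)^2+r_ir_j|\mathbf n_i-\mathbf n_j|^2$ gives
\[
|\mathbf n_i-\mathbf n_j|=\tau\ell/\sqrt{r_ir_j}\ge\tau\ell/(2R_i).
\]
The distance from $y$ to the line through the sites is at most $r_ir_j|\mathbf n_i-\mathbf n_j|/\ell\le2\tau R_i$. The face lies on a convex surface, namely a hyperplane or one sheet of a hyperboloid. Its area is therefore at most that of an enclosing cylinder, $C\tau^{d-2}R_i^{d-1}$. Hence $c_{ij}\le C\tau^{d-3}R_i^d/\ell$. Finally, $|\mathbf n_i-\mathbf n_j|\le2$ gives $|\Sigma_{ij}|\le2c_{ij}$.
\end{proof}

The network is connected, since a proper union of cells has positive perimeter. Let $G$ solve
\[
(\cL G)_i=1_{X_i=0}-|C_i|/|\T|,\qquad\int_\T G=0 .
\]
The derivative of $|C_i|=\mu(\{X_i\})/\bar\mu$ in $m_0$ is $\bar\mu^{-1}(\cL G)_i$. The inverse function theorem, applied modulo constants, gives $\partial\psi/\partial m_0=-G/\bar\mu$. Consequently,
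\begin{equation}\label{eq:derivative}
u_\mu(y)-u_{\mu-m_0\delta_0}(y)=-\int_0^{m_0}\bar\mu^{-1}G(y)\dd m ,
\end{equation}
where the integrand is evaluated with mass $m$ at the origin. On a face, $G(y)$ is the value on one of the cells containing $y$.

\paragraph{Removing the added sites.} The cells of $0$ and $z$ may be tiny, so we eliminate them. They are far apart compared with $\max R$. For an added site $k$, isoperimetry gives $c_k:=\sum_jc_{kj}\ge c|C_k|^{1-1/d}\ge c|C_k|$. Extend each function $v$ on $\eta$ by $v_k:=\sum_jc_{kj}v_j/c_k$, and add $c_{ik}c_{kj}/c_k$ to $c_{ij}$. The energy is unchanged, because
\[
\tfrac12\sum_{i,j}\frac{c_{ik}c_{kj}}{c_k}(v_i-v_j)^2=\sum_jc_{kj}(v_j-v_k)^2=\min_t\sum_jc_{kj}(v_j-t)^2 .
\]
From now on, sites, $c_{ij}$ and $\cL$ refer to this network on $\eta$, whose cells have volume in $[\frac12,2]$. Write
\[
\cE(v,w)=\sum_iw_i(\cL v)_i,\qquad\cE(v)=\cE(v,v),\qquad\nabla_iv=\Big(\sum_jc_{ij}(v_i-v_j)^2\Big)^{1/2}.
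\]
The neighbors of $X_i$ lie within distance $5R_i$, so there are at most $CR_i^d$ of them. Let $\mathsf Dv$ be the distributional gradient of the piecewise constant function $v$. Lemma~\ref{lem:cond} and the preceding identity give
\begin{equation}\label{eq:network}
\sum_jc_{ij}|X_i-X_j|^2\le CR_i^C,\qquad|\mathsf Dv|(A)\le C\sum_{\dist(X_i,A)\le5R_i}R_i^C\,\nabla_iv .
\end{equation}
For the first bound, apply the identity to the coordinate functions. For the second, use $|\Sigma_{ij}|\le(2c_{ij}|\Sigma_{ij}|)^{1/2}$ on each original face.

Let $\tG$ be the restriction of $G$ to $\eta$, extended in this way. The lower bound on $c_k$ shows that $\int|G-\tG|\le C$, and that $|G-\tG|\le CL^{-d}$ outside the cell of the origin. Moreover,
\begin{equation}\label{eq:greeneq}
\cL\tG=\pi_0-\pi_1,
\end{equation}
where $\pi_0$ is a probability vector on the former neighbors of $0$, and $\pi_1$ is a probability vector with entries in $(0,CL^{-d}]$. Test \eqref{eq:greeneq} against $\tG$ truncated at two levels. For any set $A$ of sites, with $A^+$ the union of $A$ and its neighbors, this gives
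\begin{equation}\label{eq:levels}
\sum_{i\in A}(\nabla_i\tG)^2\le2\osc_{A^+}\tG .
\end{equation}

\subsection{Pointwise bounds}

Fix $2<p<p_1<2d/(d-2)$ and a large $q=q(d)$. For a ball $B$ of radius $r$, put
\[
K(B):=1+r^{-d}\sum_{X_i\in4B}R_i^q,\qquad\|v\|_{s,A}:=\Big(r^{-d}\sum_{X_i\in A}|v_i|^s\Big)^{1/s}.
\]
By Theorem~\ref{thm:rays}, each moment of $K(B)$ is bounded uniformly over balls with $r\ge1$.

\begin{lemma}[Local boundedness]\label{lem:bounded}
Let $B=B(x,r)$ with $100R(x)\le r\le L/100$. If $|\cL v|\le f$ at the sites of $2B$, for a constant $f$, then
\[
\max_{X_i\in B}|v_i|\le CK(B)^C\big(\|v\|_{p,2B}+r^2f\big).
\]
\end{lemma}

\begin{proof}
Write $K=K(B)$. If $r$ is bounded or $K\ge cr$, the assertion holds without any equation, since $\max_B|v|\le r^{d/p}\|v\|_{p,2B}$. We may therefore assume that $r$ is large and that $R_i\le\sqrt r$ in $4B$.

For $\phi$ supported in $2B$, apply the $BV$ Sobolev inequality to $|\phi|^b$, with $b=p_1(d-1)/d$. By \eqref{eq:network} and Cauchy--Schwarz,
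\[
\Big(\sum_i|\phi_i|^{p_1}\Big)^{1-1/d}\le C\cE(\phi)^{1/2}\Big(\sum_iR_i^C|\phi_i|^{2b-2}\Big)^{1/2}.
\]
Since $2b-2<p_1$, H\"older's inequality yields
\begin{equation}\label{eq:sobolev}
\|\phi\|_{p_1,2B}^2\le CK^Cr^{2-d}\cE(\phi).
\end{equation}
We also use the algebraic identity
\begin{equation}\label{eq:cacc}
\cE(\zeta g)=\cE(g,\zeta^2g)+\tfrac12\sum_{i,j}c_{ij}g_ig_j(\zeta_i-\zeta_j)^2 .
\end{equation}

Normalize so that $\|v\|_{p,2B}+r^2f\le1$. For $M\ge1$, let
\[
t_k=M(1-2^{-k}),\qquad B_k=\big(1+\tfrac1{k+1}\big)B,\qquad A_k=\|(v-t_k)_+\|_{p,B_k}\le1 .
\]
Take $g=(v-t_{k+1})_+$. Let $\zeta$ be a $C(k+1)^2/r$-Lipschitz cutoff that equals one on $B_{k+1}$ and vanishes beyond the sphere halfway between $\partial B_{k+1}$ and $\partial B_k$. For $k\le d\log_2r+1$, all neighbors of its support lie in $B_k$.

At most $r^d(2^{k+1}A_k/M)^p$ sites of $B_k$ have $g>0$, so $\|g\|_{1,B_k}\le C^{k+1}A_k^2$. Also, $\cE(g,\zeta^2g)\le f\sum_i\zeta_i^2g_i$. From \eqref{eq:network}, \eqref{eq:cacc} and H\"older's inequality we get $r^{2-d}\cE(\zeta g)\le C^{k+1}KA_k^2$. Then \eqref{eq:sobolev} gives
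\[
A_{k+1}\le C^{k+1}K^CA_k(A_k/M)^{1-p/p_1}.
\]
For a small constant $\lambda\le\frac12$ and a suitable $M=CK^C$, induction yields $A_k\le\lambda^k$. At $k=\lceil d\log_2r\rceil$ this implies $v\le M+1$ in $B$. Apply the same argument to $-v$.
\end{proof}

\begin{lemma}[Decay]\label{lem:decay}
For each $r\ge0$ there is a random variable $\Xi_r$, determined by $\eta$ and with each moment bounded uniformly in $r$ and $L$, such that
\[
\sup_{|y|\ge r}\big(|\tG(y)|+|u_\mu(y)-u_{\mu-m_0\delta_0}(y)|\big)\le\Xi_r(1+r)^{2-d}.
\]
\end{lemma}

\begin{proof}
Let $k_0$ be the least integer with $\eps_02^{k_0}\ge R(0)$. Define $S_{k_0}=\{|x|\le2^{k_0}\}$, and $S_k=\{2^{k-1}<|x|\le2^k\}$ for $k>k_0$. With $s_k=2^k/(200d)$ and oscillations taken over sites, set
\[
\omega_k=2^{k(d-2)}\sup_{x\in S_k}\osc_{B(x,s_k)}\tG,\qquad K_k=1+2^{-kd}\sum_{|X_i|\le2^{k+1}}R_i^q .
\]
Put $\omega_k=0$ if $k<k_0$ or $S_k$ is empty.

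Let $B=B(x,s_k)$ with $x\in S_k$, and let $O=\osc_{5B}\tG$. A covering by overlapping balls gives $O\le Cs_k^{2-d}(\omega_{k-1}+\omega_k+\omega_{k+1})$. Let $t$ be the average of $\tG$ over $3B$. The $BV$ Poincar\'e inequality, \eqref{eq:network} and \eqref{eq:levels} give
\[
\|\tG-t\|_{1,2B}\le C(K_ks_k^{2-d}O)^{1/2},\qquad\|\tG-t\|_{p,2B}\le O^{1-1/p}\|\tG-t\|_{1,2B}^{1/p}.
\]
For $k>k_0$, Lemma~\ref{lem:bounded} applies with $f=CL^{-d}$. For $k=k_0$, its conclusion holds trivially, with $K_k$ in place of $K(B)$, because $K_{k_0}\ge c2^{k_0}$. By Young's inequality,
\[
\omega_k\le CK_k^C(1+\omega_{k-1}+\omega_k+\omega_{k+1})^{1-1/(2p)}\le C'K_k^{C'}+\tfrac16(\omega_{k-1}+\omega_k+\omega_{k+1}).
\]
Summing these inequalities with geometric weights gives $\omega_k\le\bar\omega_k:=C\sum_{l\ge0}2^{-|k-l|}K_l^C$. The variables $\bar\omega_k$ have uniformly bounded moments.

Let $t_*$ be the value of $\tG$ at the point farthest from the origin. Follow a path from $y$ to that point along which the distance from the origin increases. For $|y|\ge r$ this gives
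\[
|\tG(y)-t_*|\le C\sum_{(1+r)/4\le2^l\le CL}2^{l(2-d)}\bar\omega_l .
\]
Integrate over $y$ and use $|\int\tG|\le C$ to obtain $|t_*|\le CL^{-d}\sum_{2^l\le CL}4^l\bar\omega_l$. This proves the bound for $\tG$.

For $|y|>R(0)$, the bound for the potentials follows from \eqref{eq:derivative}. Their difference is 2-Lipschitz, so the bound extends to the remaining points after enlarging $\Xi_r$ by a power of $R(0)$.
\end{proof}

The lemma holds with the origin moved to any fixed point, by the same proof.

\subsection{The local limit}

Let $\eta^\infty$ be a unit Poisson process on $\R^d$.

\begin{lemma}[Local limit]\label{lem:local}
There is a random function $u^\infty$, determined by $\eta^\infty$, with the following property. Let $L\to\infty$ along any sequence of admissible processes $\eta$, coupled to agree with $\eta^\infty$ on each bounded set with probability tending to one. Then $u_\eta-u_\eta(0)\to u^\infty$ locally uniformly in probability.
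\end{lemma}

\begin{proof}
Fix $\ell$. Pack $\T$ with a grid of cubes of side $\ell$, leaving volume $O(\ell L^{d-1})$ uncovered, and translate this packing by an independent uniform vector. On each cube let $w$ be a measurably chosen optimizer for $H_\ell(0)$, and set $w=0$ elsewhere. Apply Lemma~\ref{lem:gain} with $S=\eta$, $w_0=u_\eta$ and $w_1=w$. Using $U_{1/2}$ as a competitor in \eqref{eq:dual} gives
\[
\bar\eta\int(U_{1/2}-w_{1/2})\le\tfrac12\Big(F(\eta)+\int w\dd(\eta-\bar\eta\dd x)\Big).
\]
The expectation of the right side is $\frac12(H_\ell(0)-H(0)+o(1))|\T|$. By Lemma~\ref{lem:gain} and stationarity, for each fixed ball $B$,
\[
\lim_{\ell\to\infty}\limsup_{L\to\infty}\E\int_B|\nabla(U_{2/3}-U_{1/3})|=0 .
\]
The function $U_{2/3}-U_{1/3}$ is 2-Lipschitz and equals $(w-u_\eta)/3$ on $\eta$. Hence $\osc_{\eta\cap B}(w-u_\eta)\to0$ in probability in the same double limit.

For fixed $\ell$, we can couple the grid offsets so that, with probability tending to one, $w|_B$ equals a random function that does not depend on $L$. The increments of $u_\eta$ between points of $\eta^\infty$ are therefore Cauchy in probability. By the ray bound, they determine $u_\eta-u_\eta(0)$ locally. Interleaving sequences shows that the limit is the same for all of them. It depends only on $\eta^\infty$, as one sees by taking $\eta$ to be the restriction of $\eta^\infty$ to $Q_L$.
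\end{proof}

Uniqueness of the limit shows that $u^\infty$, modulo constants, is equivariant under translations and under the symmetries of the cube. The cell diameters are tight, so the limiting cells are bounded and have volume one. By Lemma~\ref{lem:cond}, the cells and conductances converge locally to those of $u^\infty$. A subsequential limit in law of $R$ provides, on an enlarged probability space, a Lipschitz function with the same tail bound. With this function the counting bound, Lemma~\ref{lem:cond} and \eqref{eq:network} hold for the limiting network.

\subsection{Homogenization}

For a function $v$ on the sites of either network, define the vector measure
\[
\mathsf Jv:=\tfrac12\sum_{i,j}c_{ij}(v_j-v_i)(X_j-X_i)\,\mathrm{Unif}[X_i,X_j].
\]
Then $\int\nabla\phi\cdot\mathsf d\mathsf Jv=\cE(v,\phi)$ for smooth compactly supported $\phi$.

Let $\mathfrak H$ be the class of random functions $V$ on the limiting network such that $\cL V=0$, the increments of $V$ are jointly stationary with $\eta^\infty$, and $\osc_{B(0,1)}V\in L^s(\PP)$ for every $s<2$. By Lemma~\ref{lem:cond} and H\"older's inequality, $\mathsf DV$ and $\mathsf JV$ then have finite intensities. Denote their mean vectors per unit volume by $\langle\mathsf DV\rangle$ and $\langle\mathsf JV\rangle$.

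\begin{lemma}[Effective conductivity]\label{lem:ohm}
There is $\kk\in\R$ such that $\langle\mathsf JV\rangle=\kk\langle\mathsf DV\rangle$ for every $V\in\mathfrak H$.
\end{lemma}

\begin{proof}
Taking the conditional expectation of $V-V(0)$ given $\eta^\infty$ preserves the class and both mean vectors. We may thus assume that the increments of $V$ are determined by $\eta^\infty$, and so are ergodic. Such functions form a vector space.

Suppose that $\langle\mathsf DV\rangle=0$. Choose $s<2$ with $sd/(d-s)>p$. By the ergodic theorem, $\nabla(V*\rho)(r\,\cdot)$ tends weakly to zero in $L^s_{\rm loc}$, almost surely. By the compact Sobolev embedding, there are constants $t_r$ with $r^{-1}((V*\rho)(r\,\cdot)-t_r)\to0$ in $L^p(B(0,4))$.

Next, $|V-V*\rho|(x)\le\osc_{B(x,1)}V$. Cover $B(0,4r)$ by $O(r^d)$ unit cubes and use the inequality between the $\ell^p$ and $\ell^s$ norms. The averaged $L^p$ norm of $V-V*\rho$ on this ball is $O_\PP(r^{d/s-d/p})=o_\PP(r)$.

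Now apply \eqref{eq:cacc} to $g=V-t_r$, with a cutoff between $B(0,r)$ and $B(0,2r)$. With probability tending to one,
\[
r^{-d}\sum_{|X_i|\le r/2}(\nabla_iV)^2\le Cr^{-d-2}\sum_{|X_i|\le3r}R_i^C(V_i-t_r)^2 .
\]
The right side tends to zero in probability, by H\"older's inequality. Stationarity forces $\nabla_iV=0$ for all $i$, so $\mathsf JV=0$.

Hence $\langle\mathsf JV\rangle$ is a linear function of $\langle\mathsf DV\rangle$ on the subspace of attained mean gradients. The symmetries of the cube preserve this subspace and commute with the map. So the subspace is $\{0\}$ or $\R^d$, and the map is scalar.
\end{proof}

\begin{lemma}[Convergence of the Green function]\label{lem:green}
We have $\kk>0$. With $a:=1/\kk$, along any sequence of admissible processes, parameters and points $y$ with $|y|\to\infty$,
\[
|y|^{d-2}\big(\tG(y)-a\Gamma_\T(y)\big)\to0\quad\text{in }L^2(\PP).
\]
\end{lemma}

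\begin{proof}
By Lemma~\ref{lem:decay}, it is enough to prove convergence in probability along a subsequence. We may assume that either $|y|/L\to0$, in which case we set $r=|y|$, or $|y|/L$ is bounded below, in which case we set $r=L$. In the second case we may take the rescaled torus $\T/r$ to be fixed. Denote it by $\mathcal M$, and let $\mathcal M=\R^d$ in the first case. Restrict to $\cA\cap\{R(0)\le\sqrt r\}$, whose probability tends to one. Put $v=r^{d-1}\tG$ and $g=r^{d-2}\tG(r\,\cdot)$.

\emph{Step 1: the flux relation.} We claim that for every smooth $\zeta$ with compact support in $\mathcal M\setminus\{0\}$,
\begin{equation}\label{eq:flux}
Y_L:=r^{-d}\int\zeta(x/r)\dd(\mathsf Jv-\kk\,\mathsf Dv)\to0\quad\text{in probability}.
\end{equation}
By linearity, assume that $\zeta$ is a probability density. Let $\xi$ be an independent point with density $r^{-d}\zeta(\cdot/r)$, and set
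\[
\mathcal D(x):=R(x)^{-d}\sum_{|X_i-x|\le20R(x)}(\nabla_iv)^2 .
\]
By \eqref{eq:levels} and Lemma~\ref{lem:decay}, $\E\mathcal D(\xi)$ is bounded. By \eqref{eq:network} and the $BV$ Poincar\'e inequality on $B(x,10R(x))$,
\[
\osc_{B(x,1)}v+(|\mathsf Jv|+|\mathsf Dv|)(B(x,1))\le CR(x)^C\mathcal D(x)^{1/2}.
\]
At $x=\xi$ the left side is therefore bounded in $L^s(\PP)$ for each $s<2$.

If \eqref{eq:flux} fails, there are $\delta>0$ and, along a subsequence, events $E_L$ of probability at least $\delta$ on which a fixed component of $Y_L$, or of $-Y_L$, exceeds $\delta$. Condition on $E_L$ and move the origin to $\xi$. The sites, the function $R$ and the increments of $v$ are tight for local convergence. Take a subsequential limit, and call the limiting function $V$.

A fixed translation changes the law of $\xi$ by $O(1/r)$ in total variation, so the limit is stationary. Its point process has density at most $1/\delta$ with respect to the Poisson law. By ergodicity it is Poisson.

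The distances from $\xi$ to $0$ and $z$ tend to infinity in probability. Apply Lemma~\ref{lem:decay} to remove first the atom at $0$ and then the atom at $z$. This shows that $u_\mu-u_\eta\to0$ locally around $\xi$. By Lemma~\ref{lem:local}, the cells and conductances converge to those of $u^\infty$. This identification survives the conditioning: the densities are bounded by $1/\delta$, and $u^\infty$ can be approximated in probability by continuous local functions of the points.

Near $\xi$ we have $|\cL v|\le Cr^{d-1}L^{-d}\to0$. Hence $V\in\mathfrak H$. By the uniform integrability established above,
\[
\E[Y_L\mid E_L]=\E[\rho*(\mathsf Jv-\kk\,\mathsf Dv)(\xi)\mid E_L]+o(1)\to\langle\mathsf JV\rangle-\kk\langle\mathsf DV\rangle=0 .
\]
This contradicts the choice of $E_L$ and proves \eqref{eq:flux}.

\emph{Step 2: the limiting equation.} The bounds in Step 1 control $g$ locally in $BV$ away from $0$, and Lemma~\ref{lem:decay} gives $\E|g(x)|\le C|x|^{2-d}$. Thus $g$ is tight in $L^1_{\rm loc}(\mathcal M)$. Let $g_*$ be a limit in law. It satisfies the same pointwise bound, and has mean zero if $\mathcal M$ is a torus.

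Test \eqref{eq:greeneq} against $\phi(\cdot/r)$, where $\phi\in C_c^\infty(\mathcal M)$ is constant near $0$. The vector $\pi_1$ is obtained from the uniform distribution by moving each point $x$ a distance $O(R(x))$. So \eqref{eq:flux} gives
\[
-\kk\int g_*\Delta\phi=\phi(0)-|\mathcal M|^{-1}\int\phi ,
\]
where $|\R^d|^{-1}=0$. A general test function can be made constant near $0$ by modifying it on $B(0,\delta)$. This changes its Laplacian by $O(1/\delta)$ there, whereas $\E\int_{B(0,\delta)}|g_*|=O(\delta^2)$. The identity therefore holds for all test functions.

In particular, $\kk\neq0$, and $g_*-\kk^{-1}\Gamma_{\mathcal M}$ is harmonic, with $\Gamma_{\R^d}:=\Gamma_\infty$. It vanishes by the mean-zero condition on the torus, and by the decay bound and the mean value property on $\R^d$. Thus $g\to\kk^{-1}\Gamma_{\mathcal M}$ in $L^1_{\rm loc}$, in probability.

\emph{Step 3: uniform convergence and the sign.} By Lemma~\ref{lem:decay}, the convergence also holds in $L^p_{\rm loc}$ away from $0$. Cover a compact subset of $\mathcal M\setminus\{0\}$ by $O(\delta^{-d})$ balls $B(x,\delta)$. On each, apply Lemma~\ref{lem:bounded}, after rescaling, to $g-\kk^{-1}\Gamma_{\mathcal M}(x)$. The resulting bound is $K^C(O(\delta)+o_\PP(1))$. By the moment bounds, all the factors $K^C$ are at most $\delta^{-1/2}$ except with probability $O(\delta)$. Letting $L\to\infty$ and then $\delta\to0$ proves uniform convergence on compact subsets of $\mathcal M\setminus\{0\}$. As $r^{d-2}\Gamma_\T(r\,\cdot)$ converges to $\Gamma_{\mathcal M}$ on such sets, the asserted convergence follows.

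Finally, suppose that $\kk<0$, and take $r=L$. The limit then tends to $-\infty$ at the origin. By uniform convergence, with high probability $\tG$ has a local maximum at a site away from the support of $\pi_0$. At that site $\cL\tG\ge0$, whereas \eqref{eq:greeneq} gives $\cL\tG<0$. Hence $\kk>0$.
\end{proof}

\subsection{Conclusion of the proof}

Part (i) follows from \eqref{eq:envelope} and Lemma~\ref{lem:decay} with $m_1=0$. For (ii), take $m_1=0$ and $m_0=1$ in \eqref{eq:derivative}. For (iii), combine \eqref{eq:envelope} and \eqref{eq:derivative} to get, on $\cA$,
\[
D_0D_zF=\int_0^1\!\!\int_0^1\bar\mu^{-1}G(z)\dd m_0\dd m_1 .
\]
In both formulas $\bar\mu=1+O(L^{-5/4})$, and $G=\tG+O(L^{-d})$ outside $B(0,R(0))$. Lemma~\ref{lem:green} holds along arbitrary sequences of parameters, and hence uniformly in them. Minkowski's inequality now gives (ii) and (iii). In (ii), the event $R(0)\ge|y|$ contributes $o(|y|^{2-d})$, by Lemma~\ref{lem:decay} and the tail bound on $R(0)$. \qed

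\end{document}
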